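\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Mbar}{\overline{M}}

\begin{document}

\title{Big normal bundles and the holomorphic anomaly equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

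\begin{abstract}
We prove the BCOV Feynman rule, finite generation, and the holomorphic anomaly equation, in all genera and all K\"ahler parameters, for every Calabi-Yau 3-fold which is a hyperplane section of a normal 4-fold other than a cone. More generally, it suffices that the 3-fold be a divisor with big normal bundle on a nonsingular projective 4-fold which has no holomorphic 3-forms and carries all of its divisor classes.

The 4-fold need not be Fano, and no quotient presentation or mirror theorem is used. The algebraic variety on which the holomorphic ambiguities live is constructed from the Gromov-Witten invariants.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Higher genus series}
Let $X$ be a Calabi-Yau 3-fold: a nonsingular complex projective 3-fold with $K_X\cong\oh_X$ and $H^1(X,\oh_X)=0$. Fix a basis $H_1,\ldots,H_h$ of $H^2(X,\QQ)$. Let $\Lambda$ be the ring of series $\sum c_\beta Q^\beta$ over effective curve classes modulo torsion, and let $\LL$ be its fraction field. The derivations
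$$\partial_aQ^\beta=(H_a\cdot\beta)\,Q^\beta$$
extend to the algebraic closure $\overline\LL$. The genus $g$ Gromov-Witten series is
$$\cF_g=\sum_\beta N_{g,\beta}\,Q^\beta\,.$$
In genus 0 and 1, we add the classical terms in $t=\log Q$.

Bershadsky, Cecotti, Ooguri, and Vafa \cite{BCOV} predicted that $\cF_g$ is a sum over stable graphs. The edges carry series from a finite list independent of $g$, and the vertices carry algebraic functions on the moduli space of the mirror of $X$. This Feynman rule implies finite generation \cite{AL,YY} and the holomorphic anomaly equation.

Lho and Pandharipande \cite{LP} gave a geometric proof of the last two properties for local $\PP^2$, with the compact case as their motivation. The quintic was then treated by Chang, Guo, and Li \cite{CGL1,CGL2} and by Guo, Janda, and Ruan \cite{GJR1}, and hypersurfaces in weighted projective spaces by Lei \cite{Lei}. For the quintic, the conifold gap \cite{CGYZ} and the Landau-Ginzburg correspondence \cite{GJR2} have since followed. These arguments start from an explicit quotient presentation of $X$ and a hypergeometric mirror theorem. For anticanonical divisors in general nonsingular Fano varieties, an algebraic description in genus 0 is due to Iritani, Mann, and Mignon \cite{IMM}.

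We prove the Feynman rule in all genera from the positivity of a normal bundle.

\subsection{Positively embedded 3-folds}
An {\em ambient 4-fold} for $X$ is a nonsingular projective 4-fold $M$ which contains $X$ as a divisor and satisfies:
\begin{enumerate}
\item[$\bullet$] $H^0(M,\Omega^3_M)=0$,
\item[$\bullet$] restrictions of divisor classes of $M$ span $H^2(X,\QQ)$.
\end{enumerate}

\begin{Def}
The 3-fold $X$ is {\em positively embedded} if there are ambient 4-folds $M_1,\ldots,M_r$, carrying ample classes with a common restriction to $X$, for which $\sum_i c_1(N_{X/M_i})$ is big.
\end{Def}

The main case is $r=1$, where the condition is just that $N_{X/M}$ be big. Nothing is assumed about $K_M$ away from $X$. We show in Section \ref{amb} that, up to deformation, every Calabi-Yau hyperplane section of a normal 4-fold other than a cone is positively embedded. Further examples are given there.

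\subsection{The Feynman rule}\label{rule}
Let $H=H^{\mathrm{even}}(X,\CC)$ with Poincar\'e pairing $\eta$. We use the grading
$$\deg(z^k\gamma)=k+j/2\,,\qquad \gamma\in H^j(X)\,.$$
A {\em graded system} $C$ consists of symmetric multilinear forms $C_{g,n}$ on $H[z]$, for $2g-2+n>0$, which vanish on monomial inputs unless the total degree is $n$ and the total power of $z$ is at most $3g-3+n$.

The ancestor invariants of $X$ form a graded system $\Phi$ with values in $\Lambda$. The input $z^k\gamma$ at the $i^{th}$ marking stands for $\bar\psi_i^k\,\mathrm{ev}_i^*\gamma$, where $\bar\psi_i$ is pulled back from $\Mbar_{g,n}$. By the divisor equation,
$$\Phi_{g,n}(H_{a_1},\ldots,H_{a_n})=\partial_{a_1}\cdots\partial_{a_n}\cF_g\,.$$

Let $G$ be the algebraic group of degree preserving $\CC[z]$-linear automorphisms $R(z)$ of $H[z]$ satisfying
$$R(z)1=1\,,\qquad \eta\big(R(-z)a,R(z)b\big)=c\,\eta(a,b)\quad\text{for } a,b\in H\,,$$
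for some nonzero scalar $c$. Its dimension is $(3h^2+5h+4)/2$. The entries of $R$ play the role of the propagators of \cite{BCOV}.

The group $G$ acts on graded systems on the right. The value $(C\cdot R)_{g,n}(a_1,\ldots,a_n)$ is the sum over stable graphs $\Gamma$ of genus $g$ with $n$ legs, weighted by $1/|\mathrm{Aut}(\Gamma)|$, of the contraction of
\begin{enumerate}
\item[$\bullet$] $c^{\,g(v)-1}\,C_{g(v),n(v)}$ at each vertex $v$,
\item[$\bullet$] $R(z)a_i$ at the $i^{th}$ leg,
\item[$\bullet$] $\big(c\,\eta^{-1}-(R(x)\otimes R(y))\,\eta^{-1}\big)/(x+y)$ at each edge.
\end{enumerate}
This is Givental's action \cite{Giv2}. For the quintic, it gives the A-model form of the BCOV rule of \cite{CGL2}.

\begin{Thm}\label{main}
Let $X$ be positively embedded. There exist a normal projective variety $B$ of dimension at most $h$, an effective divisor $\Delta$ on $B$, an embedding $\CC(B)\subset\overline\LL$, and an element $R\in G(\overline\LL)$ such that
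$$\Phi=f\cdot R\,,$$
where $f$ is a graded system and $f_{g,n}$ takes values in
$$H^0\big(B,\oh_B((2g-2+n)\Delta)\big)\,.$$
\end{Thm}

The variety $B$ takes the place of the moduli space of the mirror. For $g\geq2$, the series $\cF_g$ is determined by $R$, the lower genus series, and the {\em holomorphic ambiguity} $f_{g,0}$. The ambiguity lies in a vector space of dimension $O(g^h)$.

\subsection{Holomorphic anomaly}\label{hae}
Let $B^\circ\subset B\setminus\Delta$ be a nonempty affine open set. Acting on $f$ by the universal element of $G$ yields forms $\sF_{g,n}$ with values in
$$\CC[B^\circ]\otimes\CC[G]\,.$$
They specialize at $R$ to $\Phi_{g,n}$. Finite generation is an immediate consequence.

\begin{Cor}
If $X$ is positively embedded, the series $\partial_{a_1}\cdots\partial_{a_n}\cF_g$ with $2g-2+n>0$ all lie in one finitely generated $\CC$-subalgebra of $\overline\LL$ of transcendence degree at most $(h+1)(3h+4)/2$.
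\end{Cor}

Let $r_{ab}$ be the element of the Lie algebra of $G$ which vanishes on $H^0\oplus H^2\oplus H^6$ and is given on $H^4$ by
$$r_{ab}(\gamma)=-\frac z2\big(\eta(H_a,\gamma)H_b+\eta(H_b,\gamma)H_a\big)\,.$$
We write $\partial/\partial S^{ab}$ for the associated left invariant vector field on $G$.

\begin{Thm}\label{anom}
If $X$ is positively embedded, then for $g\geq2$,
$$\frac{\partial\sF_{g,0}}{\partial S^{ab}}=\frac12\sum_{i=1}^{g-1}\sF_{g-i,1}(H_a)\,\sF_{i,1}(H_b)+\frac12\,\sF_{g-1,2}(H_a,H_b)\,.$$
\end{Thm}

As in \cite{LP}, the equation concerns the polynomial lifts of the series. Algebraic independence of the generators is not claimed.

In the B-model, the propagators are built from genus 0 data. Let $\KK_0\subset\LL$ be the field generated over $\CC$ by the Yukawa couplings $\partial_a\partial_b\partial_c\cF_0$ and their derivatives.

\begin{Thm}\label{gzero}
Let $X$ be positively embedded, and suppose the classes $\beta$ with $N_{0,\beta}\neq0$ span $H_2(X,\QQ)$. Then Theorem \ref{main} holds with $\dim B=h$ and with $\CC(B)$ and the entries of $R$ algebraic over $\KK_0$. In particular, a single finite extension of $\KK_0$ contains $\cF_g$ for all $g\geq 2$.
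\end{Thm}

We do not treat all Calabi-Yau 3-folds: positivity is essential to the proof. Nor do we compute $B$ and $\Delta$, or fix the ambiguities.

\subsection{Method}
We localize on the deformation of $M$ to the normal cone of $X$. This master space was used by Fan and Lee \cite{FL} to obtain recursions for the invariants of hypersurfaces. Its equivariant invariants are polynomial in the torus weight $\lambda$, while a curve class $\beta$ of $X$ enters the localization formula with the factor $\lambda^{-N\cdot\beta}$, where $N$ is the normal bundle.

There are two steps. First, we split off the contribution of $X$ while keeping control of the poles in $\lambda$. The corresponding step for the quintic \cite{CGL1,CGL2} uses explicit formulas. Here, the holomorphic 3-form of $X$ provides an eigenvector of quantum multiplication which singles out the summand. The idea of following a summand of quantum cohomology by its Hodge structure comes from \cite{KKPY}.

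Second, a bound on poles in $\lambda$ bounds $N\cdot\beta$ for the leading term $Q^\beta$ of a series. The counting argument of Siegel \cite{Sie} for fields of meromorphic functions then produces $B$.

\subsection{Plan of the paper}
Ambient 4-folds are discussed in Section \ref{amb}. The localization formula is derived in Section \ref{loc}. The two steps above occupy Sections \ref{summand} and \ref{alg}, and the three theorems are deduced in Section \ref{proofs}.

\section{Ambient 4-folds}\label{amb}

\subsection{Hyperplane sections}
Let $Y$ be a normal projective 4-fold with an ample, globally generated line bundle $L$. We use two known results.
\begin{enumerate}
\item[$\bullet$] For general $X\in|L|$, the restriction of Weil divisor class groups $\mathrm{Cl}(Y)\to\mathrm{Cl}(X)$ is an isomorphism \cite{RS}.
\item[$\bullet$] If $H^0(Y,T_Y\otimes L^{-1})\neq0$, then $Y$ is the projective cone over a member of $|L|$ polarized by $L$ \cite{Wahl}.
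\end{enumerate}

\begin{Prop}
If the general member $X\in|L|$ is a Calabi-Yau 3-fold and $Y$ is not a cone, then $X$ is positively embedded.
\end{Prop}

\begin{proof}
Since $X$ is a nonsingular Cartier divisor, $Y$ is nonsingular along $X$. Let $M\to Y$ be a projective resolution which is an isomorphism over the nonsingular locus. By the first result, the divisor classes of $M$ span $H^2(X,\QQ)$, and $K_Y\cong L^{-1}$. A nonzero 3-form on $M$ would give a section of $T_Y\otimes L^{-1}$ on the nonsingular locus of $Y$, and so on $Y$ by reflexivity. The second result excludes this. Finally, $N_{X/M}=L|_X$ is ample.
\end{proof}

By deformation invariance, our theorems then hold for every nonsingular member of $|L|$.

\subsection{Examples}
The following Calabi-Yau 3-folds are positively embedded.
\begin{enumerate}
\item[(i)] Anticanonical divisors in nonsingular Fano 4-folds, by the Lefschetz theorem. General complete intersections in Grassmannians and the Pfaffian 3-fold in $\PP^6$ are examples.
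\item[(ii)] General members of a base point free anticanonical system on a Gorenstein Fano 4-fold with isolated canonical singularities. A resolution has no 3-forms by Kawamata-Viehweg vanishing.
\item[(iii)] Batyrev hypersurfaces whose divisor classes are all toric. The normal bundle is nef and big.
\item[(iv)] Double covers $X\to Z$ of nonsingular 3-folds with $-K_Z$ big and $b_2(X)=b_2(Z)$. Here $M=\PP(\oh_Z\oplus K_Z)$, and the normal bundle is the pull-back of $-2K_Z$. It is not required to be nef.
\end{enumerate}

The fiber product $X=S_1\times_{\PP^1}S_2$ of two general rational elliptic surfaces illustrates the case $r=2$. Let $\Sigma_i$ be the del Pezzo surface obtained by contracting a section of $S_i$. Then $S_1\times\Sigma_2$ and $\Sigma_1\times S_2$ are ambient 4-folds. Both lie in $\PP^1\times\Sigma_1\times\Sigma_2$, and the sum of the two normal classes is the restriction of the ample anticanonical class of this product.

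\subsection{Changing the normal bundle}
A class $\omega\in H^2(X,\RR)$ is {\em generic} if $\omega\cdot\beta\neq0$ for all nonzero $\beta\in H_2(X,\QQ)$. Positivity will be used only through the following result.

\begin{Lemma}\label{span}
Let $X$ be positively embedded. There are a generic class $\omega$ and ambient 4-folds $M_1,\ldots,M_s$ such that
\begin{enumerate}
\item[(i)] $\omega$ is the restriction of a real ample class on each $M_i$,
\item[(ii)] the convex cone spanned by the classes $N_i=c_1(N_{X/M_i})$ is all of $H^2(X,\RR)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with $M_1,\ldots,M_r$ from the definition. The images of their ample cones in $H^2(X,\RR)$ are open and have a common point, so they contain a common generic class $\omega$.

Let $Z\subset X$ be an effective divisor. Blow up $M_1$ along the subscheme $Z$. In local coordinates $(w,x_1,x_2,x_3)$ with $X=\{w=0\}$, the ideal of $Z$ is $(w,e(x))$. The strict transform of $X$ is the divisor $u=0$ in the nonsingular chart $w=e(x)u$. It is isomorphic to $X$ and has normal class $N_1-Z$. After resolving singularities away from $X$, we obtain a projective birational morphism $\pi:M'\to M_1$. Since $h^{3,0}$ is a birational invariant, $M'$ is an ambient 4-fold.

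To check (i) for $M'$, let $\omega_1$ be an ample lift of $\omega$ to $M_1$, let $\alpha'$ be $\pi$-ample, and let $\alpha$ be a divisor class on $M_1$ with $\alpha|_X=\alpha'|_X$. For small $\epsilon>0$, the class $\pi^*(\omega_1-\epsilon\alpha)+\epsilon\alpha'$ is ample and restricts to $\omega$.

Since $\sum_{i\leq r}N_i$ is big, every rational class $v$ near 0 can be written as
$$v=\sum_{i\le r}N_i-\frac Zm=\frac1m(N_1-Z)+\frac{m-1}{m}N_1+\sum_{1<i\le r}N_i$$
with $Z$ effective and $m\geq1$. We add to our list the 4-folds $M'$ obtained from $v=\pm\epsilon H_a$.
\end{proof}

\section{Localization}\label{loc}

\subsection{Overview}
In Sections \ref{loc} and \ref{summand}, we fix one ambient 4-fold $M$ from Lemma \ref{span}, with normal class $N$. We first express the ancestor theory of a master space as a graph sum over its fixed locus. The argument is that of \cite{CGT,Giv1}. We include it because our 1-dimensional orbits come in families which break.

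\subsection{Graph sums}
Let $(V,\eta)$ be a super vector space with an even nondegenerate supersymmetric pairing. A {\em system} on $V$ consists of even supersymmetric multilinear forms $C_{g,n}$ on $V[[z]]$, for $2g-2+n>0$, which vanish when the total power of $z$ exceeds $3g-3+n$.

An {\em isometry} is an even $z$-linear isomorphism $R:V[[z]]\to V'[[z]]$ with $\eta'(R(-z)a,R(z)b)=\eta(a,b)$ for $a,b\in V$. The pull-back $R^*C'$ of a system on $V'$ is the stable graph sum with $C'$ at the vertices, $R$ at the legs, and
\begin{equation}\label{edge}
\frac{\eta'^{-1}-(R(x)\otimes R(y))\,\eta^{-1}}{x+y}
\end{equation}
at the edges. The tensor \eqref{edge} for $R'R$ is the tensor for $R'$ plus the image under $R'\otimes R'$ of the tensor for $R$. Hence
$$(R'R)^*=R^*R'^*\,.$$
Pull-back commutes with the rescaling $(\eta,C_{g,n})\mapsto(c^{-1}\eta,c^{g-1}C_{g,n})$. The formula of Section \ref{rule} is a rescaling followed by a pull-back, so it does define an action of $G$.

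\subsection{The master space}
Let $\CC^*$ act on $\PP^1$ with tangent weight $\lambda$ at $0$. Let
$$W=\mathrm{Bl}_{X\times0}(M\times\PP^1)$$
with exceptional divisor $E$. The fixed locus is
$$F=X\sqcup M_0\sqcup M_\infty\,,$$
where $M_0$ and $M_\infty$ are copies of $M$ and $X$ is a section of the $\PP^1$-bundle $E$. The normal bundle of $X$ in $W$ has equivariant Chern roots $\lambda$ and $N-\lambda$. The equivariant class $E$ restricts to $\lambda$ on $X$ and to nilpotent classes on $M_0$ and $M_\infty$.

The lattice of curve classes of $X$ injects into the lattice $N_1(W)$ of numerical curve classes of $W$. The class $\omega$ lifts to an ample class on $W$. A very general such lift, again denoted by $\omega$, is injective as a map $N_1(W)\to\RR$.

Let $\cE$ be the field of series
$$\sum_{\gamma\in N_1(W)}c_\gamma(\lambda)\,Q^\gamma\,,\qquad c_\gamma\in\CC(\lambda)\,,$$
which have only finitely many terms with $\omega\cdot\gamma$ below any given bound. The {\em leading term} is the one with $\omega\cdot\gamma$ least. We write $a\equiv b$ if all terms of $a-b$ have $\omega\cdot\gamma>0$. Define
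$$\cA\subset\cM\subset\cE\,,$$
where $\cA$ is the ring of series with all $c_\gamma\in\CC[\lambda]$ and $\cM$ is its fraction field. The ring $\cA$ is the Tate algebra in the variable $\lambda$ over a complete valued field. In particular, it is a principal ideal domain. A divisor class $\xi$ on $W$ defines a derivation $\partial_\xi Q^\gamma=(\xi\cdot\gamma)Q^\gamma$ which preserves $\cA$.

The equivariant cohomology $H^*_{\CC^*}(W)$, odd classes included, is a free $\CC[\lambda]$-module with a perfect pairing $\eta_W$. The equivariant ancestor invariants of $W$ form a system $C^W$ {\em with values in $\cA$}. Restriction to the fixed locus identifies
$$V=H^*_{\CC^*}(W)\otimes_{\CC[\lambda]}\cE=H^*(F)\otimes\cE\,.$$

\subsection{Genus 0 operators}
The {\em twisted theory} of $F$ is defined by inserting the inverse equivariant Euler class of $R\pi_*$ of the normal bundle $N_{F/W}$. Its pairing is $\eta_W$. For an even class $\tau\equiv0$, let $*_\tau$ be the twisted quantum product. Let $S_\tau(z)$ be the fundamental solution, normalized by
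$$\eta_W\big(b,S_\tau(z)^{-1}a\big)=\eta_W(b,a)+\Big\langle\!\Big\langle\frac{b}{-z-\psi}\,,\,a\Big\rangle\!\Big\rangle_{0,2}\,.$$
The double bracket includes any number of {\em background} insertions $\tau$. We denote by $*$ and $S_W$ the corresponding objects for $W$, with background 0.

We use the following standard facts \cite{CG,Giv2}. The first two also hold for $W$.
\begin{enumerate}
\item[(a)] We have $S_\tau^*(-z)S_\tau(z)=1$. For an equivariant divisor class $\xi$,
$$z\partial_\xi S_\tau=\big((\xi+\partial_\xi\tau)*_\tau\big)\,S_\tau-S_\tau\,(\xi\,\cup)\,.$$
\item[(b)] The genus 0 two-point tensor with descendents $\frac1{-x-\psi_1}$ and $\frac1{-y-\psi_2}$, together with the unstable term $\frac{\eta_W^{-1}}{-x-y}$, equals
$$\frac{(S_\tau(x)^{-1}\otimes S_\tau(y)^{-1})\,\eta_W^{-1}}{-x-y}\,.$$
\item[(c)] In the stable range, a descendent insertion $a(\psi)$ in the background $\tau$ equals the ancestor insertion $[S_\tau a]_+(\bar\psi)$. Here $[\,\cdot\,]_+$ discards negative powers of $z$.
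\end{enumerate}

For an even series $\sT\in zV[[z]]$ with $\sT\equiv0$, define
$$C^F_{g,n}(a_1,\ldots,a_n)=\sum_{m\geq0}\frac1{m!}\big\langle\!\big\langle a_1(\bar\psi),\ldots,a_n(\bar\psi),\sT(\bar\psi),\ldots,\sT(\bar\psi)\big\rangle\!\big\rangle_{g,n+m}\,,$$
using twisted ancestors in the background $\tau$. The system $C^F$ is a direct sum over the components of $F$. Let
$$\nabla^W_\xi=z\partial_\xi-\xi*\,,\qquad\nabla^F_\xi=z\partial_\xi-(\xi+\partial_\xi\tau)*_\tau\,.$$

\subsection{The localization formula}

\begin{Prop}\label{locf}
There are $\tau$ and $\sT$ as above and an isometry $\sR\equiv1$ of $V[[z]]$ for which
$$C^W=\sR^*C^F\,,\qquad\sR\circ\nabla^W_\xi=\nabla^F_\xi\circ\sR\,.$$
\end{Prop}

\begin{proof}
We apply virtual localization \cite{GP}. Call a component of a fixed stable map {\em moving} if it is not mapped into $F$. At a special point of a moving component, the cotangent line has nonzero weight. The condition that a marking lie on a moving component is therefore open and closed in the fixed locus, and there $\frac1{-x-\psi}$ expands as a power series in $x$.

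Define three power series by summing localization contributions of genus 0 maps to $W$, pushed forward by evaluation:
\begin{enumerate}
\item[$\bullet$] the {\em tail} $\mathsf t(x)$ is the sum over 1-pointed maps with marking on a moving component and insertion $\frac1{-x-\psi_1}$,
\item[$\bullet$] the {\em leg} $\mathsf L(x)a$ is $a$ plus the sum over 2-pointed maps with first marking on a moving component and insertions $\frac1{-x-\psi_1}$ and $\mathrm{ev}_2^*a$,
\item[$\bullet$] the {\em edge} $\mathsf E(x,y)$ is the sum over 2-pointed maps with both markings on moving components and insertions $\frac1{-x-\psi_1}$ and $\frac1{-y-\psi_2}$.
\end{enumerate}
We will not need to evaluate these series.

Given a fixed map in the stable range, consider the maximal connected subcurves which are mapped into $F$ and are not contracted by stabilization of the domain. They are the vertices of a stable graph. The rest of the curve consists of tails, legs, and edges, attached along moving components. The attaching nodes have nonzero smoothing weight, so they persist in the fixed locus, and each contributes $\frac1{-\psi-\psi'}$. Hence $C^W$ is a stable graph sum of twisted descendent invariants of $F$ in the background $\mathsf t(\psi)$, with $\mathsf L(\psi)$ at the legs and $\mathsf E(\psi,\psi')$ at the edges. The ancestor classes of $W$ restrict to the ancestor classes of the vertices.

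Since $\mathsf t\equiv0$, we can solve
$$[S_\tau\mathsf t]_+=\tau+\sT\,,\qquad\sT\in zV[[z]]\,,$$
for $\tau$, order by order in $Q$. Since $[S_\tau\tau]_+=\tau$, fact (c) replaces the background $\mathsf t(\psi)$ by the background $\tau$ and ancestor insertions $\sT$. A product of $m\geq1$ insertions $\sT$ vanishes on $\Mbar_{0,2+m}$ for dimension reasons. So the new markings do not alter the ancestor classes at the legs. For the same reason, genus 0 two-point functions in the backgrounds $\mathsf t$ and $\tau$ agree. We conclude that $C^W$ is the graph sum with vertices $C^F$, legs
$$\sR=[S_\tau\mathsf L]_+\,,$$
and edges $[(S_\tau\otimes S_\tau)\mathsf E]_+$.

It remains to identify the legs and edges. For a power series $a(x)$, define $a^\sharp(x)$ by
$$\eta_W(b,a^\sharp(x))=\eta_W(b,a(x))+\Big\langle\!\Big\langle\frac b{-x-\psi}\,,\,a(\psi)\Big\rangle\!\Big\rangle_{0,2}$$
in the twisted theory. By (b), $a^\sharp=S_\tau^{-1}[S_\tau a]_+$.

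Now localize the two-point functions of $W$. Their coefficients are rational in $x$ and $y$, and we expand at 0. A marking lies either on a moving component or on a subcurve mapped into $F$. The operation $\sharp$ sums over these two cases. Therefore
$$S_W^{-1}a=(\mathsf La)^\sharp\,,\qquad\text{so}\qquad\sR=S_\tau S_W^{-1}\,.$$
By (a), $\sR$ is an isometry and intertwines the connections.

Similarly, the two-point tensor of $W$ is the sum of two terms. Maps with both markings on one connected subcurve mapped into $F$ give the two-point tensor of $F$. The others give $\mathsf E$ with $\sharp$ applied in both variables. Applying $S_\tau\otimes S_\tau$ and using (b) for both theories, we find
$$[(S_\tau\otimes S_\tau)\mathsf E]_+=\frac{(\sR(x)\otimes\sR(y))\,\eta_W^{-1}-\eta_W^{-1}}{-x-y}\,.$$
This is the tensor \eqref{edge}.
\end{proof}

\section{The summand of $X$}\label{summand}

\subsection{Overview}
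Let $\tau_2$ be the component of $\tau$ in $H^2(X)$. The substitution
\begin{equation}\label{phi}
\varphi(Q^\beta)=(-\lambda)^{-N\cdot\beta}\,e^{\tau_2\cdot\beta}\,Q^\beta
\end{equation}
defines an embedding of fields $\varphi:\LL\to\cE$. The order of the pole at $\lambda=0$ in the coefficients of $\varphi(\Phi)$ may grow with $\beta$. We show here that one element of $G$ moves the whole system into $\cM$.

\begin{Prop}\label{mero}
There are $R_M\in G(\cE)$ and a nonzero $D\in\cA$ such that, for the graded system
$$\Psi=\varphi(\Phi)\cdot R_M\,,$$
every form $D^{2g-2+n}\,\Psi_{g,n}$ takes values in $\cA$.
\end{Prop}

\subsection{The degree filtration}
An operator on $H^*(X)[[z]]$ is {\em filtered} if it does not lower degree. The component of $\sT$ on $X$ has the form $(1-u)z$ plus terms of degree at least 2, where $u\in\cE$ and $u\equiv1$.

\begin{Lemma}\label{vertex}
Let $a_1,\ldots,a_n\in H^*(X)[z]$ be homogeneous. If $\sum\deg a_i>n$, then $C^F_{g,n}(a_1,\ldots,a_n)=0$. If $n>0$, the $a_i$ are even, and $\sum\deg a_i=n$, then
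$$C^F_{g,n}(a_1,\ldots,a_n)=(-\lambda^2)^{g-1}\,u^{2-2g-n}\,\varphi\big(\Phi_{g,n}(a_1,\ldots,a_n)\big)\,.$$
\end{Lemma}

\begin{proof}
The virtual dimension of a space of stable maps to $X$ is the number of markings. Ancestor invariants do not depend on the component of $\tau$ in $H^0(X)$. All other components of $\tau$ and $\sT$ have degree at least 1, and the vanishing follows.

When $\sum\deg a_i=n$, only $\tau_2$, the term $(1-u)z$, and the degree 0 part of the twisting class contribute. By Riemann-Roch, the last is
$$\lambda^{g-1}(-\lambda)^{g-1-N\cdot\beta}\,.$$
The divisor and dilaton equations give the factors $e^{\tau_2\cdot\beta}$ and $u^{2-2g-n}$.
\end{proof}

By the same dimension count, $a*_\tau b$ has no terms of degree below $\deg a+\deg b$. Hence, on $H^*(X)$,
\begin{equation}\label{mu}
(\xi+\partial_\xi\tau)*_\tau=\mu_\xi+(\text{an operator raising degree by at least }1)
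\end{equation}
for a scalar $\mu_\xi\in\cE$.

\subsection{The projector}
Let $\cM\{z\}$ be the ring of series $\sum a_kz^k$ for which there is a nonzero $D\in\cA$ with $D^{k+1}a_k\in\cA$ for all $k$. It is a local ring with residue field $\cM$ and is preserved by the derivations $\partial_\xi$. All matrices of operators on $V$ are taken in a $\CC[\lambda]$-basis of $H^*_{\CC^*}(W)$.

Let $\mathrm{pr}_X$ be the projection of $H^*(F)$ onto $H^*(X)$, and let
$$\Pi=\sR^{-1}\,\mathrm{pr}_X\,\sR=\sum_{k\geq0}\Pi_kz^k\,.$$

\begin{Lemma}\label{proj}
The entries of $\Pi$ lie in $\cM\{z\}$, and $\mu_\xi\in\cM$ for all $\xi$.
\end{Lemma}

\begin{proof}
By Proposition \ref{locf}, $\sR(0)$ conjugates $E*$ to $(E+\partial_E\tau)*_\tau$. On $H^*(X)$, the latter operator has the single eigenvalue $\mu_E\equiv\lambda$. On $H^*(M_0)\oplus H^*(M_\infty)$, it is congruent to a nilpotent operator. So $\Pi_0$ is the spectral projector of $E*$ for $\mu_E$, and no other eigenvalue is congruent to $\lambda$.

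The module $H^*_{\CC^*}(W)$ has a Hodge decomposition, with $\lambda$ of type $(1,1)$. Since virtual classes are algebraic, $E*$ preserves the grading by $p-q$. We have
$$h^{4,1}(M)=h^{3,0}(M)=0\,,\qquad h^{3,0}(X)=1\,.$$
By localization, the summand with $p-q=3$ is free of rank 1, and its generator restricts to 0 on $M_0$ and $M_\infty$. The generator is thus an eigenvector of $E*$. Its eigenvalue lies in $\cA$ and is congruent to $\lambda$. Hence
$$\mu_E\in\cA\,.$$
It follows that $\Pi_0$ is defined over $\cM$. Taking the trace of $\xi*$ on the image of $\Pi_0$ shows $\mu_\xi\in\cM$.

The operator $\Pi$ is idempotent and commutes with $\nabla^W_E$. So
\begin{align*}
[E*,\Pi_{k+1}]&=\partial_E\Pi_k\,,\\
\Pi_{k+1}-\Pi_0\Pi_{k+1}-\Pi_{k+1}\Pi_0&=\sum_{j=1}^k\Pi_j\Pi_{k+1-j}\,.
\end{align*}
With respect to the splitting given by $\Pi_0$, the first equation determines the off-diagonal blocks of $\Pi_{k+1}$, since the two blocks of $E*$ have no common eigenvalue. The second determines the diagonal blocks. Therefore
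$$\Pi_{k+1}=\ell(\partial_E\Pi_k)+\ell'\Big(\sum_{j=1}^k\Pi_j\Pi_{k+1-j}\Big)$$
for linear operators $\ell$ and $\ell'$ defined over $\cM$ and independent of $k$. Let $D$ be a common denominator of $\ell$, $\ell'$, and $\Pi_1$. By induction, $D^{2k-1}\Pi_k$ has entries in $\cA$ for all $k\geq1$.
\end{proof}

\subsection{A frame}

\begin{Lemma}\label{frame}
There is an isometry $\Theta$ from $(H^*(X)[[z]],\eta)$ onto the image of $\Pi$, with entries in $\cM\{z\}$, such that
\begin{enumerate}
\item[(i)] $\sR\Theta$ is filtered,
\item[(ii)] $\sR\Theta(1)-\sR\Pi(1)$ has no term of degree 0.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose equivariant divisor classes $\xi_a$ on $W$ which restrict to $H_a$ on $X$. The operators
$$\mathsf D_a=-\nabla^W_{\xi_a}-\mu_{\xi_a}$$
commute with $\Pi$ and preserve vectors with entries in $\cM\{z\}$. By \eqref{mu}, $\sR\mathsf D_a\sR^{-1}$ raises degree on $H^*(X)[[z]]$ by at least 1.

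By hard Lefschetz, $H$ has a basis of monomials in the classes $H_a$. Define $\Theta'$ on this basis by
$$\Theta'(H_{a_1}\cdots H_{a_k})=\mathsf D_{a_1}\cdots\mathsf D_{a_k}\Pi(1)\,.$$
On $H$, the operator $\sR\Theta'$ is filtered, and its value at $z=0$ is congruent to the identity. The space $H^3(X)\otimes\cM$ and the odd part of the image of $\Pi_0$ are symplectic vector spaces over $\cM$ of equal dimension. Define $\Theta'$ on $H^3(X)$ as a symplectic isomorphism between them followed by $\Pi$. Then $\Theta'$ is an isomorphism onto the image of $\Pi$ which satisfies (i) and (ii).

We now correct the pairing. Define $P(z)$, with entries in $\cM\{z\}$, by
$$\eta_W\big(\Theta'(-z)a,\Theta'(z)b\big)=\eta(a,P(z)b)\,.$$
Then $P^*(-z)=P(z)$. The twisted pairing of elements of $H^*(X)[z]$ of degrees $i$ and $j$ involves only powers $z^k$ with $k\geq i+j-3$. Hence $P$ is filtered. After composing $\Theta'$ with automorphisms of $H^4$ and $H^6$ defined over $\cM$, we may assume that the degree preserving part of $P(0)$ is the identity. Then $P(0)-1$ is nilpotent, so the binomial series for $P^{-1/2}$ converges $z$-adically. Only $O(k+1)$ powers of $P-1$ contribute to the coefficient of $z^k$, so $P^{-1/2}$ has entries in $\cM\{z\}$. We take $\Theta=\Theta'P^{-1/2}$.
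\end{proof}

\subsection{Proof of Proposition \ref{mero}}
Let $V'$ be the kernel of $\Pi_0$. The same square root correction turns $1-\Pi$ into an isometry from $V'[[z]]$ onto the kernel of $\Pi$. Adding it to $\Theta$, we obtain an isometry
$$\widehat\Theta:\big(H^*(X)\oplus V'\big)[[z]]\to V[[z]]$$
with entries in $\cM\{z\}$. For $n>0$, let $\Psi_{g,n}$ be the restriction of $(\widehat\Theta^*C^W)_{g,n}$ to inputs in $H[z]$ of total degree $n$.

The system $C^W$ has values in $\cA$. In each graph, the number of legs, the number of edges, and the total power of $z$ are at most $3(2g-2+n)$. So there is a nonzero $D\in\cA$ for which all the forms $D^{2g-2+n}\Psi_{g,n}$ take values in $\cA$.

On the other hand, by Proposition \ref{locf},
$$\widehat\Theta^*C^W=(\sR\widehat\Theta)^*C^F\,.$$
The operator $\sR\widehat\Theta$ is block diagonal and the graphs are connected. So all vertices contributing to $\Psi_{g,n}$ lie on $X$. The legs are filtered. The even part of each edge tensor has degree at least 2, and the part involving $H^3(X)$ has degree at least 3. The total degree at the vertices is thus at least the number of flags. By Lemma \ref{vertex}, the degree at each vertex must equal its valence. Only the degree preserving part $R'$ of $\sR\Theta$ on $H[z]$ and the degree 2 part of the edges contribute.

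The leading part of the twisted pairing on $X$ is $(-\lambda^2)^{-1}\eta$. So $R'$ multiplies $\eta$ by $-\lambda^2$, and the degree 2 part of an edge is
$$\frac{-\lambda^2\eta^{-1}-(R'(x)\otimes R'(y))\,\eta^{-1}}{x+y}\,.$$
Write $R'(1)=u'\cdot1$. The class $\Pi_0(1)$ is the unit of the image of $\Pi_0$ under $*$. By Lemma \ref{frame} (ii), we have $\Psi_{0,3}(1,a,b)=\eta(a,b)$ for $a,b\in H$. Lemma \ref{vertex} evaluates the same expression as $u'u^{-1}\eta(a,b)$. So $u'=u$.

Therefore $R_M=u^{-1}R'$ lies in $G(\cE)$, with $c=-\lambda^2/u^2$. After moving one factor of $u$ from each flag to its vertex, the graph sum becomes
$$\Psi_{g,n}=\big(\varphi(\Phi)\cdot R_M\big)_{g,n}\qquad\text{for }n>0\,.$$

Finally, define $\Psi_{g,0}$ by the same formula. Since $R_M$ fixes $z\cdot1$, the dilaton equation at the vertices gives
$$\Psi_{g,1}(z\cdot1)=(2g-2)\,\Psi_{g,0}\,.$$
After replacing $D$ by $D^2$, the bound holds for $n=0$ also.\qed

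\section{Algebraization}\label{alg}

\subsection{Overview}
We now use all the 4-folds $M_1,\ldots,M_s$ of Lemma \ref{span}. Each gives rings $\cA_i\subset\cM_i\subset\cE_i$ and an embedding $\varphi_i:\LL\to\cE_i$. Define the field
$$\FF=\{\,y\in\LL\ |\ \varphi_i(y)\in\cM_i\text{ for all }i\,\}\,.$$
For a tuple $D=(D_1,\ldots,D_s)$ of nonzero elements $D_i\in\cA_i$, let
$$U(D)=\{\,y\in\LL\ |\ D_i\,\varphi_i(y)\in\cA_i\text{ for all }i\,\}\,.$$
The field $\FF$ is the union of the vector spaces $U(D)$. We have $1\in U(D)$ and $U(D)U(D')\subset U(DD')$. We will prove that $\FF$ is a function field and that the spaces $U(D^k)$ lie in linear systems.

\subsection{Leading exponents}
Let $\nu(y)$ be the exponent of the leading term of $y\in\LL^\times$ with respect to $\omega$. Let $\rho\leq h$ be the rank of the lattice $\nu(\FF^\times)$. Let $\delta(D_i)$ be the order of vanishing at $\lambda=0$ of the leading coefficient of $D_i$. The function $\delta$ is additive on products.

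\begin{Lemma}\label{count}
There is a constant $C_0$ such that, for all $D$,
$$\dim U(D)\leq C_0\big(1+\max_i\delta(D_i)\big)^\rho\,.$$
\end{Lemma}

\begin{proof}
Let $y\in U(D)$ be nonzero. By \eqref{phi}, the leading coefficient of $\varphi_i(y)$ is a nonzero constant times $\lambda^{-N_i\cdot\nu(y)}$. The leading coefficient of $D_i\varphi_i(y)$ is a polynomial in $\lambda$. So
$$N_i\cdot\nu(y)\leq\delta(D_i)\qquad\text{for all }i\,.$$
By Lemma \ref{span}, the polyhedron defined by the inequalities $N_i\cdot\beta\leq1$ is bounded. The possible values of $\nu(y)$ are therefore points of a lattice of rank $\rho$ in a dilate of a fixed polytope. The dimension of $U(D)$ is the number of values which occur.
\end{proof}

Choose $x_1,\ldots,x_\rho\in\FF$ with linearly independent leading exponents. Distinct monomials in the $x_j$ have distinct leading exponents, so the $x_j$ are algebraically independent.

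\begin{Lemma}
The field $\FF$ is a finite extension of $\CC(x_1,\ldots,x_\rho)$.
\end{Lemma}

\begin{proof}
Fix $D$ with all $x_j\in U(D)$. Let $y\in U(D')$, and suppose $1,y,\ldots,y^m$ are linearly independent over $\CC(x_1,\ldots,x_\rho)$. The monomials
$$y^ax_1^{b_1}\cdots x_\rho^{b_\rho}\,,\qquad0\leq a\leq m\,,\quad0\leq b_j<d\,,$$
are $(m+1)d^\rho$ independent elements of $U(D^{\rho d}D'^m)$. Letting $d\to\infty$ in Lemma \ref{count} gives a bound on $m$ which does not depend on $D'$. So the elements of $\FF$ are algebraic of bounded degree, and the primitive element theorem applies.
\end{proof}

\subsection{Poles}
Let $B_0$ be the normalization of $(\PP^1)^\rho$ in $\FF$, with respect to the coordinates $x_j$.

\begin{Prop}\label{poles}
For every $D$, there is an effective divisor $\Delta_0$ on $B_0$ such that
$$U(D^k)\subset H^0\big(B_0,\oh(k\Delta_0)\big)\qquad\text{for all }k\geq1\,.$$
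\end{Prop}

\begin{proof}
We may assume $\rho>0$ and replace $D$ by a multiple. We first arrange that $x_j\in U(D)$ for all $j$ and that
\begin{equation}\label{deriv}
\frac{\partial}{\partial x_j}\,U(D^k)\subset U(D^{k+2})\,.
\end{equation}
For \eqref{deriv}, note that $\partial_\xi\log\varphi_i(x_j)\equiv\xi\cdot\nu(x_j)$. So the matrix $\big(\partial_{\xi_a}\varphi_i(x_j)\big)$ over $\cM_i$ has rank $\rho$. Hence $\partial/\partial x_j$ is the restriction to $\FF$ of an $\cM_i$-linear combination of the derivations $\partial_{\xi_a}$. If $D_i$ clears the denominators of these combinations, then \eqref{deriv} holds.

Next, we claim there is a constant $C_1$ such that every $y\in U(D^k)$ has at most $C_1k$ polar prime divisors on $B_0$, counted with multiplicity. Let $K_j$ be the field generated over $\CC$ by the $x_l$ with $l\neq j$. Every prime divisor of $B_0$ is a place of $\FF/K_j$ for some $j$. If $y$ is algebraic over $K_j$, it has no poles at these places. Otherwise, the number of such poles is at most
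$$[\FF:K_j(y)]\leq d\cdot[\FF:\CC(x_1,\ldots,x_\rho)]\,,$$
where $d$ is the degree of $x_j$ over $K_j(y)$. The monomials
$$y^ax_1^{b_1}\cdots x_\rho^{b_\rho}\,,\qquad0\leq a\leq d/k\,,\quad0\leq b_l<d\,,$$
are then at least $d^{\rho+1}/k$ independent elements of $U(D^{(\rho+1)d})$. By Lemma \ref{count}, $d/k$ is bounded. The claim follows.

It remains to show that only finitely many prime divisors occur as poles of elements of $\bigcup_kU(D^k)$. We need only consider divisors meeting the locus where $B_0$ is \'etale over $\CC^\rho$. Suppose $e$ of these occur. A general linear combination gives a single $y\in U(D^k)$ with poles along all $e$. A general constant linear combination $\theta$ of the $\partial/\partial x_j$ is generically transverse to each of them. So $\theta^my$ has a pole of order greater than $m$ along each. By \eqref{deriv} and the claim,
$$em\leq C_1(k+2m)\qquad\text{for all }m\,.$$
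Hence $e\leq2C_1$. We take $\Delta_0$ to be the sum of all polar divisors which occur, with multiplicity $\lceil C_1\rceil$.
\end{proof}

\section{Holomorphic anomaly for $X$}\label{proofs}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}
Graded systems truncated to $2g-2+n\leq m$ form a finite dimensional affine space on which $G$ acts algebraically. Let $O_m$ be the orbit of the truncation of $\Phi$. It is a variety over $\LL$.

We claim $O_m$ is defined over $\FF$. By Proposition \ref{mero}, the base change of $O_m$ along $\varphi_i$ is the orbit of a point $\Psi_i$ with coordinates in $\cM_i$. Consider the reduced Gr\"obner basis of the ideal of the closure of $O_m$ for a fixed monomial order. Its formation commutes with field extension. So $\varphi_i$ maps its coefficients into $\cM_i$ for every $i$, and the coefficients lie in $\FF$. The closure is thus defined over $\FF$, and so is its unique open orbit $O_m$.

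The stabilizers of the truncations of $\Phi$ form a decreasing sequence of algebraic subgroups, which is constant for $m\geq m_0$. For such $m$, the truncation map $O_m\to O_{m_0}$ is an isomorphism defined over $\FF$. Choose a point of $O_{m_0}$ over a finite Galois extension $\FF'\subset\overline\LL$ of $\FF$. Its lifts to the orbits $O_m$ form a graded system $f$ with values in $\FF'$, and
$$\Phi=f\cdot R\qquad\text{for some }R\in G(\overline\LL)\,.$$
Let $B$ be the normalization of $B_0$ in $\FF'$. Then $\dim B=\rho\leq h$.

We must bound the poles of $f$. Extend each $\varphi_i$ to an embedding of algebraic closures. For $\sigma\in\mathrm{Gal}(\FF'/\FF)$, the system $\varphi_i(\sigma f)$ lies in the orbit of $\Psi_i$ and is algebraic over $\cM_i$. So
$$\varphi_i(\sigma f)=\Psi_i\cdot R_{i,\sigma}\qquad\text{for some }R_{i,\sigma}\in G(\overline{\cM}_i)\,.$$
Fix a basis $\{b\}$ of $\FF'$ over $\FF$, and write $k=2g-2+n$. Each graph in the sum for $(\Psi_i\cdot R_{i,\sigma})_{g,n}$ has degree $O(k)$ in the entries of $R_{i,\sigma}$ and $c^{\pm1}$, and the numbers $2g(v)-2+n(v)$ at its vertices add up to $k$. By Proposition \ref{mero}, there is a nonzero $D_i\in\cA_i$ such that all values of
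$$D_i^{\,k}\,\varphi_i\big(\sigma(b\,f_{g,n})\big)$$
are integral over $\cA_i$, for all $b$, $\sigma$, $g$, and $n$. Sum over $\sigma$. Since $\cA_i$ is integrally closed, the values of $\mathrm{Tr}_{\FF'/\FF}(b\,f_{g,n})$ lie in $U(D^k)$. By Proposition \ref{poles}, their poles are bounded by $k\Delta_0$. Finally,
$$f_{g,n}=\sum_b\mathrm{Tr}_{\FF'/\FF}(b\,f_{g,n})\,b^\vee\,,$$
where $\{b^\vee\}$ is the dual basis. We take $\Delta$ to be the pull-back of $\Delta_0$ plus the polar divisors of the functions $b^\vee$.\qed

\subsection{Proof of Theorem \ref{anom}}
Since $G$ acts on the right,
$$\frac{\partial\sF}{\partial S^{ab}}=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\ \sF\cdot\exp(\epsilon\,r_{ab})\,.$$
The element $\exp(\epsilon\,r_{ab})$ has $c=1$, and its edge tensor is
$$\frac\epsilon2\,(H_a\otimes H_b+H_b\otimes H_a)\,.$$
For $n=0$, the terms linear in $\epsilon$ come from the stable graphs with exactly one edge. The separating graphs give the sum in Theorem \ref{anom}, and the graph with a loop gives the last term.\qed

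\subsection{Proof of Theorem \ref{gzero}}
Let
$$\HH=zH^0\oplus H^2\oplus z^{-1}H^4\oplus z^{-2}H^6$$
be the degree 1 part of $H[z^{\pm1}]$, with the symplectic form
$$\Omega(a,b)=\mathrm{Res}_{z=0}\,\eta\big(a(-z),b(z)\big)\,.$$
The group $G$ acts faithfully on $\HH$, preserves $\Omega$ up to scale, and fixes the vector $z$.

The genus 0 part of a graded system $C$ defines a formal function on $zH^0\oplus H^2$. The graph of its differential, translated by $-z$, is a Lagrangian germ $\cL(C)\subset\HH$. We use two facts from Givental's genus 0 formalism \cite{CG,Giv2}, restricted to degree 1. First,
$$\cL(C\cdot R)=R^{-1}\cL(C)\,.$$
Second, let $S(t)$ be the fundamental solution of $z\partial_aS=H_a*S$ for the small quantum product of $X$, acting on $\HH$ with entries in $\Lambda[t]$. Let $J(t)=S(t)^{-1}z$. Then $\cL(\Phi)$ is the germ of a cone, parameterized near $(w,s)=(1,0)$ by
$$(w,s)\mapsto-w\,S(t)J(t+s)\,.$$
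By the dilaton equation, $\cL(\Phi)$ is defined over $\KK_0$.

\begin{Lemma}\label{quad}
If the classes with $N_{0,\beta}\neq0$ span $H_2(X,\QQ)$, then no nonzero quadratic form on $\HH\otimes\overline\LL$ vanishes on $\cL(\Phi)$.
\end{Lemma}

\begin{proof}
Such a form gives a linear relation among the pairwise products of the coordinates of $J$ which is also satisfied by all their derivatives. By the Wronskian criterion, a nonzero quadratic form with coefficients in $\CC$ then vanishes on $J$. So the space
$$\mathfrak s=\{\,Y\in\mathfrak{sp}(\HH)\ |\ \Omega(YJ,J)=0\,\}$$
is nonzero. Translating $t$ by $v\in H^2$, with $Q$ fixed, multiplies $J$ by $e^{-v/z}$. Hence $\mathfrak s$ is preserved by the commuting nilpotent operators $\mathrm{ad}(v/z)$, and contains a nonzero $Y$ which commutes with all $v/z$.

The vector $z$ generates $\HH$ under the operators $v/z$. So $Y$ is multiplication by a class. Since $Y\in\mathfrak{sp}(\HH)$, the class has the form $v/z+p/z^3$ with $v\in H^2$ and $p\in H^6$. Then
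$$0=\Omega(YJ,J)=\pm\int_Xp\ \pm\ 2\sum_{\beta\neq0}(v\cdot\beta)\,N_{0,\beta}\,Q^\beta\,.$$
So $p=0$ and $v=0$, a contradiction.
\end{proof}

By the parameterization, $\partial_a$ deforms $\cL(\Phi)$ in the same way as the linear vector field $z^{-1}H_a*$. Suppose a linear vector field
$$Y=\sum_au_a\,z^{-1}H_a*\ +\ r\,,\qquad u_a\in\overline\LL\,,\quad r\in\mathrm{Lie}(G)\otimes\overline\LL\,,$$
is tangent to $\cL(\Phi)$. Since the germ is a Lagrangian cone, the quadratic form $\Omega(Y\cdot,\cdot)$ vanishes on it. By Lemma \ref{quad}, $Y$ is a scalar. But $Y(z)=\sum u_aH_a$, so all $u_a$ vanish and $r=0$.

Thus, for a jet $j$ of $\cL(\Phi)$ of sufficiently high order,
\begin{enumerate}
\item[(i)] the stabilizer of $j$ in $G$ is finite,
\item[(ii)] the vectors $\partial_aj$ are linearly independent modulo the tangent space to the orbit of $j$.
\end{enumerate}

Let $K$ be the smallest field of definition, containing $\CC$, of the orbit of $j$. Then $K\subset\KK_0$, and $K\subset\FF$ by the argument of Section \ref{pfmain}. If $K$ had transcendence degree less than $h$, a nonzero combination $\sum u_a\partial_a$ would annihilate $K$. It would then move $j$ tangentially to its orbit, contrary to (ii). So $\dim B=h$, and $\CC(B)$ is algebraic over $K\subset\KK_0$.

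By (i), only finitely many elements of $G$ carry the jet of $\cL(f)$ to $j$. Both jets are algebraic over $\KK_0$, and hence so is $R$. The field generated over $\KK_0$ by $\CC(B)$ and the entries of $R$ is therefore a finite extension. By Theorem \ref{main}, it contains $\cF_g$ for all $g\geq2$.\qed

\begin{thebibliography}{99}

\bibitem{AL} M. Alim and J. D. L\"ange, {\em Polynomial structure of the (open) topological string partition function}, JHEP {\bf 10} (2007), 045.

\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, and C. Vafa, {\em Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. {\bf 165} (1994), 311--427.

\bibitem{CGL1} H.-L. Chang, S. Guo, and J. Li, {\em Polynomial structure of Gromov-Witten potential of quintic 3-folds via NMSP}, arXiv:1809.11058.

\bibitem{CGL2} H.-L. Chang, S. Guo, and J. Li, {\em BCOV's Feynman rule of quintic 3-folds}, arXiv:1810.00394.

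\bibitem{CGYZ} H.-L. Chang, S. Guo, L. You, and H. Zhang, {\em Conifold gap for the quintic threefold}, arXiv:2609.13921.

\bibitem{CG} T. Coates and A. Givental, {\em Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. {\bf 165} (2007), 15--53.

\bibitem{CGT} T. Coates, A. Givental, and H.-H. Tseng, {\em Virasoro constraints for toric bundles}, arXiv:1508.06282.

\bibitem{FL} H. Fan and Y.-P. Lee, {\em Towards a quantum Lefschetz hyperplane theorem in all genera}, arXiv:1712.03573.

\bibitem{Giv1} A. Givental, {\em Semisimple Frobenius structures at higher genus}, arXiv:math/0008067.

\bibitem{Giv2} A. Givental, {\em Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. {\bf 1} (2001), 551--568.

\bibitem{GP} T. Graber and R. Pandharipande, {\em Localization of virtual classes}, Invent. Math. {\bf 135} (1999), 487--518.

\bibitem{GJR1} S. Guo, F. Janda, and Y. Ruan, {\em Structure of higher genus Gromov-Witten invariants of quintic 3-folds}, arXiv:1812.11908.

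\bibitem{GJR2} S. Guo, F. Janda, and Y. Ruan, {\em All genus Landau-Ginzburg/Calabi-Yau correspondence for quintic 3-folds}, arXiv:2612.38690.

\bibitem{IMM} H. Iritani, E. Mann, and T. Mignon, {\em Quantum Serre theorem as a duality between quantum D-modules}, arXiv:1412.4523.

\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, and T. Y. Yu, {\em Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Lei} P. Lei, {\em Higher-genus Gromov-Witten theory of one-parameter Calabi-Yau threefolds I, II}, preprints, 2024.

\bibitem{LP} H. Lho and R. Pandharipande, {\em Stable quotients and the holomorphic anomaly equation}, Adv. Math. {\bf 332} (2018), 349--402.

\bibitem{RS} G. V. Ravindra and V. Srinivas, {\em The Grothendieck-Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. {\bf 15} (2006), 563--590.

\bibitem{Sie} C. L. Siegel, {\em Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten}, Nachr. Akad. Wiss. G\"ottingen (1955), 71--77.

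\bibitem{Wahl} J. Wahl, {\em A cohomological characterization of $\PP^n$}, Invent. Math. {\bf 72} (1983), 315--322.

\bibitem{YY} S. Yamaguchi and S.-T. Yau, {\em Topological string partition functions as polynomials}, JHEP {\bf 07} (2004), 047.

\end{thebibliography}

\end{document}
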